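# CRITICAL LOTKA–VOLTERRA MODELS CONVERGE TO SUPER-BROWNIAN MOTION ABOVE FOUR DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We prove that the stochastic spatial Lotka–Volterra model, with fixed parameters on the boundary of its survival region, rescales to super-Brownian motion with zero drift, in the sense of finite-dimensional distributions. The result holds in every dimension $d\ge5$, for every $\alpha_0\in[1/2,1)$ and every sufficiently large fixed range. For these models it answers a question of Cox and Perkins. The process is not additive, and the proof uses neither duality nor correlation inequalities.

*AMS subject classifications.* Primary 60K35; secondary 60J68, 82C27.
*Key words and phrases.* Lotka–Volterra, critical behavior, super-Brownian motion, lace expansion.

**1. Introduction.** Neuhauser and Pacala [20] proposed a spin-flip system on $\mathbb Z^d$ as a model of two competing species. Cox and Perkins [9] proved that the rarer species rescales to super-Brownian motion with drift, provided the competition parameters approach those of the voter model along with the scaling. They asked whether a single *critical* model, in which only space, time and mass are rescaled, converges to super-Brownian motion with zero drift. We prove this for spread-out models above four dimensions, where "critical" means on the boundary of the survival region. Section 1.1 states the results, and Section 1.2 discusses earlier work and the method.

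1.1. *Lotka–Volterra models.* Let $\mathcal N=\{x\in\mathbb Z^d:0<\|x\|_\infty\le R\}$ and $M=|\mathcal N|$, and let $p$ be the uniform law on $\mathcal N$. Write $f_i$ for the frequency of type $i$ in $x+\mathcal N$. In the process $\xi_t\in\{0,1\}^{\mathbb Z^d}$ the spin at $x$ flips

$$0\to1\ \text{ at rate } f_1(f_0+\alpha_0f_1),\qquad 1\to0\ \text{ at rate } f_0(f_1+\alpha_1f_0).\tag{1.1}$$

We identify a configuration with its set of 1's. We write $\xi^A_t$ for the process started from $A$, and $\xi_t^0$ when $A=\{0\}$. The survival region $S$ is the set of $(\alpha_0,\alpha_1)$ for which $P(\xi^0_t\neq\varnothing\text{ for all }t)>0$.

*Throughout, $d\ge5$, $\alpha_0\in[1/2,1)$, and $R$ is at least some $R_0(d,\alpha_0)$.*

THEOREM 1.1. *There is an $\alpha_c\in[1-M^{-1/200},1]$ such that $(\alpha_0,\alpha_1)\in S$ if and only if $\alpha_1<\alpha_c$. When $\alpha_1=\alpha_c$, the limit $\vartheta=\lim_{t\to\infty}E|\xi_t^0|$ exists and lies in $[1/2,2]$.*

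Now fix $R$, $\alpha_0$ and $\alpha_1=\alpha_c$. Let $\xi^N$ be this one process, started from a finite set $\xi_0^N$, and put

$$X^N_t=\frac1N\sum_{x\in\xi^N_{Nt}}\delta_{x/\sqrt N}.$$

We assume:

(H) $X_0^N\to X_0$ in $\mathcal M_f(\mathbb R^d)$, and the points of $\xi^N_0$ are at least $N^{1/4}$ apart.

Some condition on the local arrangement is needed, since nearby particles compete at a rate that does not vanish with $N$. Because $d\ge5$, every finite measure $X_0$ arises in (H). Recall that super-Brownian motion with branching rate $\beta$, zero drift and diffusion coefficient $\sigma^2$ is the Markov process with $E_\mu e^{-X_t(\phi)}=e^{-\mu(V_t\phi)}$, where $\partial_tV=\frac{\sigma^2}2\Delta V-\frac\beta2V^2$ and $V_0=\phi$ (see [21]).

THEOREM 1.2. *There are $\beta,\sigma^2\in(0,\infty)$, depending only on $d$, $R$ and $\alpha_0$, such that under (H) the finite-dimensional distributions of $(X_t^N)_{t>0}$ converge to those of super-Brownian motion with branching rate $\beta$, zero drift and diffusion coefficient $\sigma^2$, started at $\vartheta X_0$.*

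We do not prove tightness on path space. We also say nothing about small ranges, other values of $\alpha_0$, or $d\le4$. The analogy with oriented percolation suggests that Theorem 1.2 fails for $d\le4$.

1.2. *Earlier work and method.* For the voter model, $\alpha_0=\alpha_1=1$, convergence to super-Brownian motion is due to Cox, Durrett and Perkins [6]. The limit theorems for (1.1) and related systems in [7–11, 15] all let the interaction weaken as $N\to\infty$. At a fixed critical point, super-Brownian limits are known in high dimensions for lattice trees [12], oriented percolation [18], the contact process [17] and percolation [2]. Those results rest on the lace expansion [5], whose terms are bounded using the fact that the interaction is repulsive. Hammond and Helmuth [16] allow a weak attraction for self-avoiding walk, by a different method from ours.

The model (1.1) is not repulsive. Nearby 1's protect each other from death, and the configuration of all 1's is an unstable trap. The effect of adding a particle is therefore not dominated by the process started from that particle.

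We replace this domination by three estimates, proved together by induction on time.

- Competition brings the density down to $O(1/t)$ by time $t$.
- Local masses are therefore concentrated. The set of sites affected by one added particle is the difference of two concentrated configurations, so it is sparse in any background.
- The attractive part of the interaction is cubic in the density. This lets us bound the collisions between that sparse set and the background.

A dynamic version of the lace expansion then gives a renewal equation for the two-point function. We invert it in real space, in the spirit of [3]. Replacing a local function by its conditional expectation at an earlier time is the device of [9]. The block estimate in Section 4 follows [4, 20]. Extinction of critical attractive systems is treated in general in [1]; here it is a by-product.

Section 2 contains the basic identities. Section 3 derives Theorem 1.2 from two propositions. Section 4 controls regions of high density, Section 5 proves the collision estimate, and Section 6 closes the induction. Theorem 1.1 and the two propositions are proved in Section 7.

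**2. Construction and decomposition.** Put $b=1-\alpha_0$, $a=1-\alpha_1$ and $a_*=M^{-1/200}$. Unless stated otherwise, $0\le a\le a_*$. With $f^A=p*1_A$, the birth and death rates are

$$c^+(f)=f-bf^2,\qquad c^-(f)=(1-f)-a(1-f)^2,$$

so the system is attractive. We write $c(x,A)$ for the flip rate at $x$. The drift of the spin at $z$ is $v^A(z)$, where

$$v^A=f^A-1_A+a1_A(1-f^A)^2-b(1-1_A)(f^A)^2 .$$

Distance is measured by $|x|=\|x\|_\infty/R$, with balls $B(x,r)$, and $\langle x\rangle=1+|x|$, $\langle t\rangle=1+t$. Constants $c,C$ do not depend on $R$, $a$ or the time horizon, and $M$ is always taken large. An event is *$r$-negligible* if its probability is at most $C_qr^{-q}$ for every $q$. Only finitely many values of $q$ enter the choice of $R_0$. Let

$$k_t(x)=M^{-1}\langle t\rangle^{-d/2}\big(1+|x|/\sqrt{\langle t\rangle}\big)^{-d-4}.$$

Then $\sum_xk_t(x)\le C$, $\ k_s*k_t\le Ck_{s+t}$ and $p\le Ck_0$. Also $k_t\le M^{-1}\langle t\rangle^{-5/2}$, because $d\ge5$.

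Let $P_t$ be the kernel of the rate one walk with steps $p$. We use the following standard estimates.

LEMMA 2.1. *We have $P_t=\tilde P_t+P'_t$, where $p*|P'_t|\le Ce^{-ct}k_t$ and $\tilde P_t$ extends smoothly to $\mathbb R^d$ with $|\partial_t^i(R\nabla)^j\tilde P_t|\le C_{ij}\langle t\rangle^{-i-j/2}k_t$. In particular $k_u*P_t\le Ck_{u+t}$. For each $C'$ there is a $c>0$ with $p*P_t(x)\ge ck_t(0)$ whenever $t\ge1/c$ and $|x|\le C'\sqrt t$.*

PROOF. Define $\tilde P_t$ by inserting in the Fourier inversion formula a smooth cutoff to frequencies of order $1/R$, and integrate by parts. At higher frequencies $\hat p\le1-c$. After the term $e^{-t}(\delta_0+tp)$ is removed, the integrand there contains $\hat p^2$, so Plancherel's theorem supplies the factor $M^{-1}$. The lower bound is the local central limit theorem. □

We use the basic monotone coupling of all initial states, built from Poisson clocks and uniform variables at each site [19]. Counting paths gives, for $r\ge M^2\langle t\rangle$,

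$$P\big(\text{a chain of updates joins }x\text{ to }B(x,r)^c\text{ in a given time interval of length }t\big)\le e^{-r}.\tag{2.1}$$

We call $B(x,M^2\langle t\rangle)$ the *light cone*. Two kinds of error terms will be dropped without comment.

- Terms from sites outside the light cone. By (2.1) these are at most $C_q(M\langle t\rangle)^{-q}k_t$, even after multiplication by a power of the distance or by a variable with polynomially bounded moments.
- Terms from $M\langle t\rangle$-negligible events inside the light cone. These obey the same bound, since $k_t\ge(M\langle t\rangle)^{-C}$ there.

For a function $G$ on configurations put $\nabla_xG(A)=G(A\cup\{x\})-G(A\setminus\{x\})$. Let

$$F_t^y(A)=Ef^{\xi^A_t}(y),\qquad\tau_t(y)=F^y_t(\{0\}),\qquad m_t=\sum_y\tau_t(y)=E|\xi_t^0|.$$

Given $x\notin A$, write $A_t=\xi_t^A$, $\ \xi_t=\xi^{A\cup\{x\}}_t$ and $D_t=\xi_t\setminus A_t$. Then $\nabla_xF^y_t(A)=Ef^{D_t}(y)\ge0$. Sites join $D_t$ at rate at most $f^{D_t}$, so $D_t$ is dominated by a pure birth process.

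Put $\chi_t=v^{\xi_t}-v^{A_t}-v^{D_t}$ and $e_t=1_{A_t}f^{D_t}+1_{D_t}f^{A_t}$. Expanding $v$ gives

$$\chi_t\le-2bf^{A_t}f^{D_t}+2e_tf^{\xi_t},\qquad|\chi_t|\le f^{A_t}f^{D_t}+4e_t.\tag{2.2}$$

A *local* function is one that depends on finitely many spins.

PROPOSITION 2.2. *Let $\varphi$ be local with $\varphi(\varnothing)=0$, and let $\Phi_t(A)=E\varphi(\xi_t^A)$. For $0\le j\le t$,*

$$\nabla_x\Phi_t(A)=E\Phi_{t-j}(D_j)+\int_j^tE\sum_z\chi_s(z)\nabla_z\Phi_{t-s}(D_s)\,ds+E[\varphi(\xi_t)-\varphi(A_t)-\varphi(D_t)].\tag{2.3}$$

*Moreover, for some $0\le e'_s\le e_s$,*

$$\begin{aligned}E[f^{A_t}(y)f^{D_t}(y')]={}&F_t^y(A)\,\tau_t(y'-x)\\&+\int_0^tE\sum_z\big[\chi_s(z)F^y_{t-s}(A_s)-e'_s(z)\nabla_zF_{t-s}^y(A_s)\big]\nabla_zF^{y'}_{t-s}(D_s)\,ds.\end{aligned}\tag{2.4}$$

PROOF. The generator is $\sum_zv^A(z)\nabla_z$. The set $D_s$ changes one site at a time, so $G(D_s)$ has drift $\sum_z(v^{\xi_s}-v^{A_s})(z)\nabla_zG(D_s)$. Applying this to $\Phi_{t-s}(D_s)$ gives (2.3).

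The sets $A_s$ and $D_s$ jump together only when a site passes from one to the other. This happens at a rate $e'_s\le e_s$. The product rule for $F^y_{t-s}(A_s)F^{y'}_{t-s}(D_s)$ now gives (2.4). □

**3. Convergence to super-Brownian motion.** In this section $\alpha_1=\alpha_c$, and constants may depend on $R$ and on the sequence in (H). For $\phi\in C_b^\infty(\mathbb R^d)$, a local $\varphi$ with $\varphi(\varnothing)=0$, and finite $A$, let

$$\Phi_u(A)=E\sum_y\phi(y/\sqrt N)\,\varphi(\xi_u^A-y).$$

Put $\varphi_0(A)=1_A(0)$. The next two propositions are proved in Section 7.

PROPOSITION 3.1. *There are $\sigma^2>0$, a linear map $\varphi\mapsto c_\varphi$ with $c_{\varphi_0}=\vartheta$, local functions $h_j$ that ignore the spin at $0$ and satisfy $h_j(\varnothing)\to1$, and a function $J=J(A,x)\ge1$, such that*

$$|\nabla_x\Phi_u(A)|\le C_\varphi\|\phi\|_\infty J^C,$$
$$|\nabla_x\Phi_{Nt}(A)-c_\varphi h_j(A-x)S_t\phi(x/\sqrt N)|\le C_\varphi\|\phi\|_\infty J^Cj^{-1/8}+o(1).$$

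*Here $S_t=e^{t\sigma^2\Delta/2}$. For fixed $j$ and $t>0$, the term $o(1)$ tends to $0$ as $N\to\infty$, uniformly in $(A,x)$.*

PROPOSITION 3.2. *Assume (H), and let $N$ be large. Then $J(A,x)\le C$ for $A\subset\xi^N_0$, and for all $q$,*

$$\sup_sE\sum_xc(x,\xi^N_s)J(\xi^N_s,x)^q\le C_qN.$$

*If $X_0\ne0$, $\varphi=\varphi_0$, $\phi=1$ and $0<s<t$, then*

$$\liminf_NN^{-1}E\sum_xc(x,\xi^N_{Ns})\big(\nabla_x\Phi_{N(t-s)}(\xi^N_{Ns})\big)^2>0.$$

PROOF OF THEOREM 1.2. We begin with a general observation. Let $G=G^N$ vanish at $\varnothing$, and put $G_u(A)=EG(\xi^A_u)$. Suppose $\sup_{A,x}|\nabla_xG_{Nu}|/J^C$ is bounded, and tends to $0$ for each $u>0$. Then $N^{-1}G(\xi^N_{Ns})\to0$ in $L^2$ for $s>0$. Indeed, the mean is $N^{-1}$ times a sum of $|\xi_0^N|$ gradients. The variance is

$$N^{-1}\int_0^sE\sum_xc(x,\xi^N_{Nu})\big(\nabla_xG_{N(s-u)}(\xi^N_{Nu})\big)^2du.$$

Both tend to $0$ by Proposition 3.2.

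Applying this to $\varphi-(c_\varphi/\vartheta)\varphi_0$ gives, for $s>0$,

$$N^{-1}\sum_y\phi(y/\sqrt N)\,\varphi(\xi^N_{Ns}-y)-(c_\varphi/\vartheta)X_s^N(\phi)\to0\quad\text{in }L^2.\tag{3.1}$$

Now take $\varphi=\varphi_0$ and consider the martingale $Z_s=E(X^N_t(\phi)\mid\mathcal F_{Ns})=N^{-1}\Phi_{N(t-s)}(\xi^N_{Ns})$. Put $\tilde X^N_s=X^N_s$ for $s>0$, and $\tilde X^N_0=\vartheta X_0^N$. Then

$$Z_s-\tilde X^N_s(S_{t-s}\phi)\to0\quad\text{in }L^2.\tag{3.2}$$

For $s=0$ this follows from Proposition 3.1 and the separation in (H). For $s>0$ apply the observation to $G(A)=\Phi_{N(t-s)}(A)-\sum_{x\in A}S_{t-s}\phi(x/\sqrt N)$.

The predictable square function of $Z$ has density

$$Q_s=N^{-1}\sum_xc(x,\xi^N_{Ns})\big(\nabla_x\Phi_{N(t-s)}(\xi^N_{Ns})\big)^2,$$

and $EQ_s\le C\|\phi\|_\infty^2$. Let $\varphi_j=c(0,\cdot)h_j^2$ and $\beta_j=\vartheta c_{\varphi_j}$ for $j\ge1$. By the two propositions and (3.1),

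$$\lim_j\limsup_NE\big|Q_s-\beta_jX^N_s((S_{t-s}\phi)^2)\big|=0,\qquad0<s<t.\tag{3.3}$$

Taking $\phi=1$ and $X_0\ne0$ shows that $\beta_j$ converges. Its limit $\beta$ is positive by Proposition 3.2.

Let $\phi\ge0$. The cubes of the jumps of $Z$ have expected absolute sum $O(1/N)$. Hence, up to an error $O(1/N)$ in $L^1$,

$$E(e^{-Z_t}\mid\mathcal F_{Ns})=e^{-Z_s}+\frac12\int_s^tE(e^{-Z_u}Q_u\mid\mathcal F_{Ns})\,du.$$

For every test function, $\|Z_u-Z_s\|_2\le C\sqrt{u-s}$. Combining this with (3.2) and (3.3), we may replace the integrand by $\beta e^{-Z_s}\tilde X^N_s(\phi^2)$, with limiting error $O(\sqrt{t-s})$. Since $V_\epsilon\phi=S_\epsilon\phi-\frac\beta2\epsilon\phi^2+O(\epsilon^2)$, we obtain

$$\limsup_NE\Big|E\big(e^{-X^N_t(\phi)}\mid\mathcal F_{Ns}\big)-e^{-\tilde X^N_s(V_{t-s}\phi)}\Big|\le C(t-s)^{3/2}.$$

The constant depends on $\phi$ and $t$ only through bounds on $t$ and on the $C^2$ norm of $\phi$. Apply this along finer and finer partitions of $[s,t]$, with the test functions $V_u\phi$. It follows that the left side is zero. Successive conditioning gives convergence of all joint Laplace functionals. □

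**4. Comparison with oriented percolation.** A region filled with 1's amplifies perturbations until the 0's invade it. The function $\Lambda$ below measures how long this takes.

LEMMA 4.1. *Let $0<\delta<1$. For large $M$ there is a function $\Lambda(A,x)\in[\log M,\infty]$, increasing in $A$ and invariant under translations and lattice symmetries, such that:*

(a) $\Lambda(A,y)\le\Lambda(A,x)+C\log\langle y-x\rangle$ *and* $\Lambda(A\cup\{z\},x)\le\Lambda(A,x)+\log M$;

(b) $Ee^{\Lambda(\xi^A_t,x)}\le CM+e^{\Lambda(A,x)-t}$;

(c) *if $\Lambda(A,x)\le\frac12\sqrt M$, then $f^A(x)\le\delta$;*

(d) *if $\sup f^A\le M^{-1/5}$, then $\Lambda(A,x)\le\log M+C$.*

PROOF. Tile $\mathbb Z^d$ by translates $Q_i$ of $B(0,1)$, indexed by $i\in\mathbb Z^d$. Call a cube *dense* if more than a fraction $\delta/4$ of it is occupied.

*Step* 1. There are constants $T_0\ge1$ and $L_0$ with the following property. Suppose $Q_0$ is not dense in $A$. Hold at 1 all sites outside $B(0,L_0+1)$, and at most $2M^{4/5}$ further sites in each cube. Then, with probability at least $1-e^{-cM}$, no $Q_i$ with $\|i\|_\infty\le1$ is dense at time $T_0$.

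To see this, solve $\dot u=(1-u)c^+(p*u)-u\,c^-(p*u)$ with $u_0=1_A$, and with $u=1$ outside the ball. The function $w=1-u$ satisfies

$$\dot w\ge(1-a)(1-w)\,p*w-(1-b)w.$$

Hence $w_1\ge c(L_0)>0$ on $B(0,L_0)$, uniformly in $R$. Let $\psi(x)=\prod_i\cos(\pi x_i/2RL_0)$ on $B(0,L_0)$, and $\psi=0$ elsewhere. For large $L_0$ we have $p*\psi\ge(1-b/8)\psi$. So $\epsilon e^{bt/2}\psi$ is a subsolution while its amplitude is at most $b/8$. Thus, after a time independent of $R$, we have $u\le1-2^{-d}b/8$ on $B(0,L_0/2)$.

From that level the constant solution, $\dot u=u(1-u)(a(1-u)-bu)$, falls below $\delta/32$ in a time independent of $L_0$. For large $L_0$, comparison gives $u_{T_0}\le\delta/16$ on the required cubes.

Next replace $p*u$ in the rates by $(p*u+\epsilon)\wedge1$. This changes $u$ by $O(\epsilon)$. Let the sites flip independently at the resulting deterministic rates. Apply Hoeffding's inequality on a fine time grid. Outside an event of probability $e^{-cM}$, this independent system, with the held sites added, has local densities at most $p*u+\epsilon$ throughout $[0,T_0]$, and it ends with none of the required cubes dense. By attractiveness it then dominates our process.

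*Step* 2. Let $U_t$ be the semigroup of $\xi$. Let $\bar U_t$ be the expectation at time $t$ when each site is held at 1 independently with probability $1/M$. For increasing $G\ge0$,

$$U_t\bar U_sG\le\bar U_{t+s}G,\qquad\bar U_sG(A\cup\{z\})\le M\bar U_sG(A).\tag{4.1}$$

Let $H(Y,A)$ be the indicator that $Q_i$ is dense for all $i\in Y$. By Step 1 and finite range dependence, $\bar U_{T_0}H(Y,\cdot)(A)\le q_0^{\,l}$ with $q_0=e^{-cM^{2/3}}$. Here $l$ counts the $i\in Y$ whose $3^d$-neighborhood contains a cube that is not dense in $A$.

Define a chain $Y_n$ by deleting each element with probability $q_0$ and replacing the others by their neighborhoods. Then $q_0^{\,l}=E_YH(Y_1,A)$. Start from $Y_0=\{0\}$, and let $n_\dagger$ be the extinction time. By the contour argument of [13], an embedded planar oriented percolation dies at step $n$ with probability at most $(Cq_0^c)^n$. Restarting it whenever it dies gives $E[e^{\sqrt Mn_\dagger};n_\dagger<\infty]\le1$. Hence

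$$V(A)=\sum_{n\ge0}e^{(n+1)\sqrt M}E[H(Y_n,A);Y_n\ne\varnothing]\quad\text{satisfies}\quad\bar U_{T_0}V\le e^{-\sqrt M}V+1.$$

Put $W=\int_0^{T_0}e^s\bar U_sV\,ds$. Splitting this integral at $T_0-t$ and using (4.1) gives $U_tW\le e^{-t}W+C$ for $t\le T_0$. Iteration extends the bound to all $t$. Define

$$e^{\Lambda(A,x)}=M+\sum_y\langle y-x\rangle^{-d-1}W(A-y).$$

Then (a) and (b) are immediate. If $f^A(0)>\delta$, then at each time $s\le1/2$ the cube $Q_0$ is dense with probability at least $1/2$. So $W(A)\ge e^{\sqrt M}/4$, which gives (c). For (d), hold $A$ at 1 as well and start from $\varnothing$. This process is stochastically increasing in time, and $V(\varnothing)=0$. The bound above therefore gives $\bar U_sV(A)\le1$ for $s\le T_0$. □

LEMMA 4.2. *Fix $\delta$ small enough. If $\Lambda(A,x)\le M^{1/4}$ and $t\le1/a_*$, then*

$$\nabla_xF^y_t(A)\le Ck_t(y-x),\qquad F^x_t(A)\le C/\langle t\rangle.$$

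*There is a $C_0$ such that $\nabla_xF_t^y(A)\le(\Lambda(A,x)+t)^{C_0}k_t(y-x)$ for all $A$ and $t$.*

PROOF. Let $\delta\le2^{-d-2}$. Two equal or adjacent sites, one of which has $f^\xi\le\delta$, have at least $2^{-d-1}M$ vacant common neighbors. So for $A',A''\subset\xi$,

$$k_0*\big[(1-1_\xi)f^{A'}f^{A''}\big]\ge c\,k_0*\big[1_{A'}(f^{A''}+M^{-1}1_{A''})1_{\{f^\xi\le\delta\}}\big],\tag{4.2}$$

with $c$ independent of $\delta$. Take $\delta\le c$. By Lemma 4.1, $P(f^{\xi_t}(z)>\delta)\le e^{-M^{1/4}}$ on $B(x,M^4)$. Also

$$v^\xi-v^A\le f^D-1_D+a1_D+b\big[1_D(f^A)^2-2(1-1_\xi)f^Af^D\big].$$

By (4.2), $u_t=k_0*E1_{D_t}$ satisfies $\dot u\le p*u-u+au+M^{-1}k_t(\cdot-x)$. Lemma 2.1 gives the first bound.

Now take $A'=A''=\xi$ in (4.2), and apply Cauchy–Schwarz over cubes of side $R$. By Jensen's inequality, $u_t=k_0*E1_{\xi_t}$ satisfies

$$\dot u\le p*u-u+au-cu^2+C/M\quad\text{on }B(x,M^3).$$

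Here $C'/\langle t\rangle$ is a supersolution for large $C'$, and the walk from $x$ leaves the ball by time $1/a_*$ with negligible probability. This gives the second bound.

If a hypothesis of the lemma fails, then $\Lambda(A,x)+t\ge M^{1/200}$. The last assertion then follows from (2.1), which gives $\nabla_xF^y_t\le(M\langle t\rangle)^Ck_t(y-x)$. □

**5. The key lemma.** Let $\kappa>0$ be a small absolute constant. We write $O(\kappa)$ for absolute multiples of it. Exponents of $\Lambda$ denoted by $C$ may depend on $\kappa$, but never on a moment order $q$. Put $C_1=C_0+3$ and

$$\omega_u=M^{-1/4}\langle u\rangle^{-9/8},\qquad\bar F_u(A,x)=\sup\{F^y_u(A):|y-x|\le(M\langle u\rangle)^3\},$$
$$\ell_t(A,x)=1\vee\sup_{u\le t}\frac{\bar F_u(A,x)}{\omega_u+\langle t\rangle^{-1}}.$$

Call $(A,x)$ *$t$-sparse* if $\Lambda(A,x)\le\log^3M$ and $\bar F_u(A,x)\le\omega_u$ for $u\le t$.

For constants $K,K'$ chosen later, let $I(T)$ be the statement that for all $t\le T$ and all $A,x,y$:

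(I1) $\nabla_xF^y_t(A)\le\Lambda(A,x)^{C_1}(M\ell_t(A,x))^\kappa k_t(y-x)$;

(I2) $\nabla_xF^y_t(A)\le Kk_t(y-x)$ if $(A,x)$ is $t$-sparse;

(I3) $F_t^y(A)\le K'/t$ if $\Lambda(A,y)\le\log^2t$.

By Lemma 4.2, $I(1/a_*)$ holds if $K$ and $K'$ are large.

*In Sections 5 and 6 we assume $I(T')$ for some $T'\ge1/a_*$, and work on $[0,T]$ with $T\le T'+1$.* By the pure birth bound on $D$, (I1) and (I2) hold on $[0,T]$ up to a constant factor. Since $\ell_t\le\langle t\rangle$,

$$\nabla_xF^y_t(A)\le C\Lambda(A,x)^{C_1}(M\langle t\rangle)^\kappa k_t(y-x).\tag{5.1}$$

We also have

$$F^y_t(A)\le C/\langle t\rangle\quad\text{if }\Lambda(A,y)\le t/4.\tag{5.2}$$

For $t\le1/a_*$ this is Lemma 4.2. For larger $t$, run the process for time $t/2$, use Lemma 4.1(b), and apply (I3).

LEMMA 5.1. *Let $s+u\le T$. Let $G=F^y_u$, or let $G(A)=\sum_{z\in A}\psi(z)$ with $0\le\psi\le k_u(y-\cdot)$. For any $\xi_0$ and $q\ge2$,*

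$$\|G(\xi_s)-EG(\xi_s)\|_q\le C_q\Lambda(\xi_0,y)^C(M\langle s+u\rangle)^{O(\kappa)}M^{-1/2}\langle u\rangle^{-5/4}.$$

PROOF. Put $t=s+u$ and $Y_v=k_{t-v}*1_{\xi_v}(y)$. Let $L$ denote any factor of the form $C_q\Lambda(\xi_0,y)^C(M\langle t\rangle)^{O(\kappa)}$.

By (5.1), a flip at $(z,v)$ changes the martingale $E(G(\xi_s)\mid\mathcal F_v)$ by at most $C\Lambda(\xi_v,z)^{C_1}(M\langle t\rangle)^\kappa k_{t-v}(y-z)$. The flip rate is at most $1_{\xi_v}(z)+f^{\xi_v}(z)$. By Lemma 4.1(a), for $j\ge2$ the $j$th powers of the jumps accumulate at rate at most

$$\big(C\Lambda(\xi_v,y)^C(M\langle t\rangle)^{2\kappa}\big)^j\big(M^{-1}\langle u\rangle^{-5/2}\big)^{j-1}Y_v.$$

By Lemma 4.1(b), $\|\Lambda(\xi_v,y)\|_q\le C_q\Lambda(\xi_0,y)$. The Burkholder–Rosenthal inequality $E|Z|^q\le C_q(E\langle Z\rangle^{q/2}+E\sum|\Delta Z|^q)$ and Hölder's inequality give

$$\|G(\xi_s)-EG(\xi_s)\|_q\le LM^{-1/2}\langle u\rangle^{-5/4}\Big(1+\int_0^s\|Y_v\|_q\,dv\Big)^{1/2}.\tag{5.3}$$

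By (5.2), $EY_v\le L/\langle v\rangle$. Let $\Gamma=\sup_{v\le s}\langle t-v\rangle^{5/4}\|Y_v-EY_v\|_q$, which is finite. The integral in (5.3) is at most $L(1+\Gamma)$. Applying (5.3) to $Y_v$ itself gives $\Gamma\le L(1+\Gamma)^{1/2}$. Hence $\Gamma\le L$. □

The next lemma assigns to each space–time point a scale beyond which the configuration is regular. Part (c) shows that this scale remains small when we condition on particles being present. The constant $C_2$ is a large multiple of $1/\kappa$. Statements about $A_s$ and $D_s$ refer to the case $\xi_0=A\cup\{x\}$.

LEMMA 5.2. *Fix $z$ and $s\le T$, and let $\lambda_z=\Lambda(\xi_0,z)<\infty$. Put $r_0=M$ if $s\ge\lambda_z^{C_2}$ or $\lambda_z\le3\log^2M$, and $r_0=M\lambda_z^{C_2}$ otherwise. There is a random variable $\zeta=\zeta(z,s)\in\{r_0,2r_0,4r_0,\dots\}$ with the following properties, where $\Xi=\zeta/M$.*

(a) *We have $\Lambda(\xi_s,z)\le\log^2\zeta+(\lambda_z-s)^+$. For $j\ge1$, $u\le T-s$ and $|y-z|\le2j(M\langle u\rangle)^3$,*
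$$F^y_u(\xi_s)\le F^y_{s+u}(\xi_0)+j\,\Xi\,\omega_u,\qquad F^y_u(D_s)\le j\,\Xi\,\omega_u.$$

(b) *For $r\ge r_0$ the event $\{\zeta=2r\}$ is $r$-negligible.*

(c) *If $r\ge r_0$ and $8r^2\le s$, then with $s'=s-4r^2$ and $B=B(z,r^6)$,*
$$P(\zeta=2r,\ \xi_s\text{ meets }B(z,2))\le C_qr^{-q}E|\xi_{s'}\cap B|,$$
$$P(\zeta=2r,\ A_s\text{ and }D_s\text{ both meet }B(z,2))\le C_qr^{-q}E\big[|A_{s'}\cap B|\,|D_{s'}\cap B|\big].$$

PROOF. Let $c_0$ be a large absolute constant. Call $r\in\{r_0,2r_0,\dots\}$ *good* if all of the following hold.

1. If $2r^2\le s$, then $\Lambda(\xi_{s-r^2},z)\le\log^2r$.
2. $\Lambda(\xi_s,z)\le\log^2r+(\lambda_z-s)^+$.
3. For $u\le r\wedge(T-s)$ and $|y-z|\le r$, both $F^y_u(\xi_s)-F^y_{s+u}(\xi_0)$ and $F_u^y(D_s)$ are at most $r^{c_0\kappa}M^{-1/2}\langle u\rangle^{-5/4}$.
4. No chain of updates joins $B(z,r^5)^c$ to $B(z,2)$ during $[(s-r^2)^+,s]$.

Let $\zeta$ be the smallest scale from which on all scales are good. Then (a) follows by using a scale $r\le4j\Xi(M\langle u\rangle)^3$, since $\kappa$ is small.

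Suppose $8r^2>s$. Then $\lambda_z^{C_2}\le8r^2$. Failure of 1, 2 or 4 is $r$-negligible by Lemma 4.1(b) and (2.1). Since $|\partial_uF^y_u|\le1$, it suffices to check 3 on a grid of polynomial size. Its first half then follows from Lemma 5.1. For the second half, (5.1) and 2 give

$$F^y_u(D_s)\le r^{O(\kappa)}k_u*1_{D_s}(y)+r^{-10}.$$

The mean of $k_u*1_{D_s}(y)$ is at most $r^{O(\kappa)}M^{-1}\langle u\rangle^{-5/2}$, by (5.1). Its fluctuation is bounded by applying Lemma 5.1 to $\xi$ and to $A$, because $1_{D_s}=1_{\xi_s}-1_{A_s}$. So $r$ is good outside an $r$-negligible event. In particular $\zeta<\infty$ a.s.

Suppose $8r^2\le s$. On $\{\zeta=2r\}$ the scale $2r$ is good and $r$ is not. So the $\mathcal F_{s'}$-measurable event $\{\Lambda(\xi_{s'},z)\le\log^2(2r)\}$ occurs. Restart the process at time $s'$ on this event. By (5.2), the conditional mean of $F^y_u(\xi_s)$ is at most $Cr^{-2}\le CM^{-1/2}\langle u\rangle^{-5/4}$ for $u$ and $y$ as in 3. By Lemmas 4.1 and 5.1, and since $D_s\subset\xi_s$, failure of $r$ is conditionally $r$-negligible. This completes (b).

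Finally, by 4 at scale $2r$, any of $\xi_s,A_s,D_s$ that meets $B(z,2)$ met $B$ at time $s'$. This gives (c). □

Now fix $x\notin A$, and let $\lambda=\Lambda(A,x)<\infty$. Let $\Theta_s$ be the least number such that

$$E[f^{A_s}(y)f^{D_s}(y')]\le\Theta_s\langle y-y'\rangle k_s(y'-x)\quad\text{for all }y,y'.$$

Put $\bar\Theta_s=\sup_{s/2\le v\le s}\Theta_v+(M\langle s\rangle)^{-10}$. Let $n^A(z)=|A\cap B(z,2)|/M$ and $I_s=n^{A_s}n^{D_s}$. By (2.2),

$$p*(|\chi_s|+e_s)\le CI_s,\qquad p*\chi_s^+\le CI_s\,n^{\xi_s}.\tag{5.4}$$

Let $|z'-z|\le1$. If $\zeta(z,s)=M$, then $(D_s,z')$ is $(T-s)$-sparse. In every case $\ell_u(D_s,z')\le\Xi$. So (I1) and (I2) give

$$\nabla_{z'}F^y_u(D_s)\le\mathcal Kk_u(y-z),\qquad\mathcal K=\begin{cases}C,&\zeta=M,\\C\zeta^{2\kappa},&\zeta>M.\end{cases}\tag{5.5}$$

We write $\mathcal L$ for any factor of the form $\lambda^C$ when $\lambda\le2\log^2M$, and $\lambda^CM^{O(\kappa)}$ otherwise. Put $s_1=\lambda^{C_2+1}$. Inside the light cone of $x$ we have $r_0=M$ if $s\ge s_1$ or $\lambda\le2\log^2M$. Summing Lemma 5.2(b,c) over $r$ gives

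$$E[I_s(z)\,\mathcal K\,\Xi^2]\le\mathcal L_s\bar\Theta_sk_s(z-x),\qquad\mathcal L_s=\begin{cases}C,&s\ge s_1,\\\mathcal L,&s<s_1.\end{cases}\tag{5.6}$$

For $s\ge s_1$, the part of this expectation on $\{\zeta>M\}$ is at most $M^{-1}\bar\Theta_sk_s(z-x)$.

A *profile* for $(A,x)$ on $[0,t]$ is a nonincreasing function $\rho_u\ge\omega_u\vee\bar F_u(A,x)$ such that $\langle u\rangle^d\rho_u$ is nondecreasing. Given a profile, put

$$\eta=1/\log M,\qquad\Delta_s=\int_0^s\rho_u\,du,\qquad\mathcal E_s=\exp\Big(\eta\int_{\lambda^2\wedge s}^s\rho_u\,du\Big).$$

LEMMA 5.3. *Let $\rho$ be a profile for $(A,x)$ on $[0,t]$, where $t\le T$. For $s\le t$:*

(a) $\bar\Theta_s\le\mathcal L\rho_s\mathcal E_s$;

(b) $|\nabla_xF^y_s(A)-\tau_s(y-x)|\le\mathcal L\Delta_s\mathcal E_sk_s(y-x)$;

(c) *if $\Delta_s\le1$, then* $E[f^{A_s}(z)f^{D_s}(z)]\ge F^z_s(A)\tau_s(z-x)-\mathcal L\Delta_s\rho_sk_s(z-x)$.

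PROOF. For $s\le s_1$, Lemma 4.2 bounds $Ef^{D_s}$ by $\lambda^Ck_s$. Lemma 5.1 bounds $f^{A_s}(y)$ by $\lambda^C\langle y-y'\rangle\rho_s$ outside a negligible event. Hence $\Theta_s\le\lambda^C(1\wedge\rho_s)$ for such $s$.

Now let $s\ge s_1$, and let $y'$ lie in the light cone. Then $F^y_s(\xi_0)\le C\rho_s\langle y-y'\rangle$ for all $y$. If $|y-x|\le(M\langle s\rangle)^3$ this follows from (5.1), and otherwise the right side exceeds 1.

Use (2.4), and discard its negative terms. Lemma 5.2(a) at $(z,v)$ gives

$$F^y_{s-v}(A_v)\le C\Xi\langle y-y'\rangle(\rho_s+\omega_{s-v}).$$

For $v\ge s_1$ it also gives, with (5.2), $n^{\xi_v}(z)\le C\Xi(v^{-1}+\omega_0)\le C\Xi\eta^2$. By (5.4)–(5.6),

$$\Theta_s\le C\rho_s+\mathcal L\int_0^{s_1}\bar\Theta_v(\rho_s+\omega_{s-v})\,dv+C\eta^2\int_{s_1}^s\bar\Theta_v(\rho_s+\omega_{s-v})\,dv.\tag{5.7}$$

The middle term is at most $\mathcal L\rho_s$. Let $\Gamma=\sup_{v\le t}\Theta_v/(\rho_v\mathcal E_v)$, which is finite by Lemma 4.2. Then $\bar\Theta_v\le C(\Gamma+1)\rho_v\mathcal E_v$. Splitting the last integral at $s/2$ shows that

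$$\int_{s_1}^s\rho_v\mathcal E_v(\rho_s+\omega_{s-v})\,dv\le C\eta^{-1}\rho_s\mathcal E_s.$$

Thus $\Gamma\le\mathcal L+C\eta(\Gamma+1)$, which proves (a).

Part (b) follows from (2.3) with $j=0$, together with (5.4)–(5.6) and (a).

For (c), bound the absolute value of the integral in (2.4) in the same way. The extra term is handled by (5.1), which gives $\nabla_zF^y_u(A_v)\le\Xi\omega_u$. The result is at most $\mathcal Lk_s\int_0^s\rho_v(\rho_s+\omega_{s-v})\,dv\le\mathcal L\Delta_s\rho_sk_s$. □

By (5.2), every pair $(A,x)$ has the profile

$$\rho_u=\min\{C\langle u\rangle^{-1},\ \ell(\omega_u+\langle t\rangle^{-1})\}+\omega_u+C\lambda^2\langle u\rangle^{-2},\qquad\ell=\ell_t(A,x).\tag{5.8}$$

For this profile, $\int_{\lambda^2\wedge t}^t\rho\le C\log(2\ell)$. Since also $\Delta_t\le C\lambda^2+C\eta^{-1}\ell^\eta$, we get

$$\bar\Theta_t\le\mathcal L\langle t\rangle^{-1+C\eta},\qquad\nabla_xF^y_t(A)\le\mathcal L\,\ell^{C\eta}k_t(y-x).\tag{5.9}$$

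**6. The expansion and the induction.** For finite $A$ let $\Lambda^*(A)=\max_{z\in A}\Lambda(A,z)$, with $\Lambda^*(\varnothing)=0$. In the next two lemmas $A$ is finite, $n=|A|+1$ and $\lambda=\Lambda^*(A\cup\{x\})$. The letter $L$ denotes any factor of the form $\lambda^C(Mn\langle t\rangle)^{O(\kappa)}$.

LEMMA 6.1. *For $t\le T$,*

$$\|\Lambda^*(\xi_t)\|_q\le(\lambda-t)^++C_q\log(Mn\langle t\rangle),$$
$$\big\||\xi_t|\big\|_q\le C_qL(n+t),\qquad\big\||D_t|\big\|_q\le C_qL\sqrt{\langle t\rangle(n+t)},$$
$$\bar\Theta_t\le L\min\{\langle t\rangle^{-1},\ nM^{-1}\langle t\rangle^{-5/2}\}.$$

PROOF. Cauchy–Schwarz, (2.1) and Lemma 4.1 give

$$E\sum_{z\in\xi_t}e^{\Lambda(\xi_t,z)/2}\le(Mn\langle t\rangle)^Ce^{(\lambda-t)^+/2},$$

and hence the first bound.

By (5.1), $E|\xi_t|\le Ln$ and $E|D_t|\le L$. The total flip rate is at most $2|\xi_v|$. The martingale argument of Lemma 5.1 therefore gives

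$$\big\||\xi_t|-E|\xi_t|\big\|_q\le C_qL\Big(\langle t\rangle\sup_{v\le t}\big\||\xi_v|\big\|_q\Big)^{1/2}.$$

The same bound holds for $|A_t|$. The next two estimates follow.

The first bound on $\bar\Theta_t$ is (5.9). The second follows from $f^{A_t}\le|\xi_t|/M$ when $t\le2s_1$. For larger $t$, repeat the derivation of (5.7) with two changes.

- Use $F^y_t(\xi_0)\le LnM^{-1}t^{-5/2}$, which holds by (5.1).
- For $v\le t/2$ use $F^y_{t-v}(A_v)\le C\Lambda^*(\xi_v)^{C_1}(Mt)^\kappa M^{-1}t^{-5/2}|\xi_v|$.

Since $\int_0^t\bar\Theta\le L$, we obtain

$$\Theta_t\le L_1t^{\kappa_1}M^{-1}t^{-5/2}\Big(n+\int_0^tv\bar\Theta_v\,dv\Big)+CM^{-1/4}\sup_{t/2\le v\le t}\bar\Theta_v,$$

with $L_1=\lambda^C(Mn)^{O(\kappa)}$ and $\kappa_1=O(\kappa)$. Let $\Gamma=\sup_t\Theta_tMn^{-1}\langle t\rangle^{5/2-\kappa_1}$. For any $v_0\ge1$, using (5.9) on $[0,v_0]$, the integral is at most $L_1v_0^2+C(\Gamma+1)nv_0^{-1/4}$. Taking $v_0=(C'L_1)^4$ with $C'$ large gives $\Gamma\le CL_1^{10}+\Gamma/2$. □

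Put $\gamma=1/24$. For a local $\varphi$ with $\varphi(\varnothing)=0$, let $\Phi_t^y(A)=E\varphi(\xi^A_t-y)$ and $\tau^\varphi_t(y)=\Phi^y_t(\{0\})$. The choice $\varphi(A)=f^A(0)$ gives $F^y_t$ and $\tau_t$.

LEMMA 6.2. *There is a signed measure $\pi=\pi_{A,x}$ on $(0,T]\times\mathbb Z^d$, not depending on $\varphi$, such that for $t\le T$,*

$$\nabla_x\Phi^y_t(A)=\tau_t^\varphi(y-x)+\int_{(0,t]}\sum_z\pi(ds,z)\,\tau^\varphi_{t-s}(y-z)+r^\varphi_t(y).$$

*The functions $p*|\pi|([t,t+1),\cdot)$ and $|r^\varphi_t|/C_\varphi$ are both at most*

$$M^{-1/130}\lambda^Cn^{4/3}\langle t\rangle^{-2-\gamma}k_t(\cdot-x).$$

*The constant $C_\varphi$ may depend on $R$, but equals $1$ for $\varphi(A)=f^A(0)$. The measures $\pi_{A,x}$ are covariant under lattice symmetries and consistent in $T$.*

PROOF. A *round* consists of two operations.

First apply (2.3) with $j=0$. This produces the term $\tau^\varphi_t(y-x)$, a final-time term, and gradients at the pairs $(D_s\setminus\{z\},z)$ with signed weights $\chi_s(z)$.

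Then run the coupling from each such pair for the time $w=\Lambda^*(D_s\cup\{z\})$, obtaining sets $A'_w$ and $D'_w$. Order $D'_w$ uniformly at random, and write

$$\nabla_z\Phi^y_{t-s}(D_s)=E\sum_{x'\in D'_w}\nabla_{x'}\Phi^y_{t-s-w}\big(A'_w\cup\{\text{predecessors of }x'\}\big).$$

If $w>t-s$, the gradient is put into the remainder instead. The final-time term also goes into the remainder.

Iterate on the new pairs. Each round takes time at least $\log M$, so the procedure ends. Let $\pi$ be the signed distribution of the elapsed time and the marked site, summed over all rounds. The identity then holds by construction.

To bound $\pi$, give a pair with parameters $(\lambda,n)$ at elapsed time $v$ the weight

$$\mathcal W=\lambda^{C_3}n^{1/3}(1+n/\langle v\rangle).$$

Consider one round from such a pair. By (5.4), the $p$-smoothed absolute mass of the first operation at time $s$ is at most $C\Theta_sk_s$. By Lemma 4.2, the second operation multiplies this by $Cw^{C_0}$ and convolves it with $k_w$. By Lemma 6.1, outside negligible events:

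- $w\le L$;
- the new size is at most $L\sqrt{\langle s\rangle(n+s)}$;
- the new value of $\lambda^{C_3}$ is at most $(Mn\lambda\langle s\rangle)^\kappa$.

Here $L$ is evaluated at time $s$. The total power of the old $\lambda$ in these factors does not depend on $C_3$, and we choose $C_3$ larger than it.

Checking the ranges $s\le n^{2/3}$, $\ n^{2/3}\le s\le n$ and $s\ge n$ separately gives

$$\min\{\langle s\rangle^{-1},n\langle s\rangle^{-5/2}\}\big(\langle s\rangle(n+s)\big)^{1/6}\le C(n+s)^{-1/36}n^{1/3}(n\wedge\langle s\rangle)\langle s\rangle^{-2-\gamma}.$$

If $n+s\le\sqrt M$, Lemma 6.1 supplies a further factor $M^{-1/2}$. In all cases we therefore gain $(M(n+s))^{-1/108}$, which absorbs the powers $O(\kappa)$. Moreover

$$(n\wedge\langle s\rangle)\big(1+n/\langle v+s\rangle\big)\le2(\langle v\rangle\wedge\langle s\rangle)\big(1+n/\langle v\rangle\big).$$

To allow for the delay $w$, insert an extra factor $w^3\le L$ and convolve in time with $\langle w\rangle^{-3}$. It follows that the $p$-smoothed, weighted absolute mass of the pairs produced after a further time in $[s,s+1)$ is at most

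$$M^{-1/120}\,\mathcal W\,(\langle v\rangle\wedge\langle s\rangle)\langle s\rangle^{-2-\gamma}k_s.$$

The remainder terms of the round obey the same bound, with $s$ the time that is left. For the final-time term, note that it vanishes for linear $\varphi$ and is otherwise at most $C_\varphi\Theta_sk_s$. Finally,

$$\sum_{v+s=t}\langle v\rangle^{-2-\gamma}(\langle v\rangle\wedge\langle s\rangle)\langle s\rangle^{-2-\gamma}\le C\langle t\rangle^{-2-\gamma}.$$

So the $j$th round contributes at most $(CM^{-1/120})^j\lambda^{C_3}n^{4/3}\langle t\rangle^{-2-\gamma}k_t$. Summing over $j$ completes the proof. □

The backward equation at $\{0\}$ is

$$\partial_t\Phi^y_t(\{0\})=-(1-a)\Phi^y_t(\{0\})+(1-b/M)\sum_zp(z)\nabla_z\Phi^y_t(\{0\}).$$

Write $\star$ for space–time convolution, and let $\varepsilon=M^{-1/150}$. By Lemma 6.2, with a new remainder,

$$\dot\tau^\varphi=p*\tau^\varphi-\tau^\varphi+a\tau^\varphi+\Pi\star\tau^\varphi+r^\varphi.\tag{6.1}$$

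Here $\Pi$ is invariant under lattice symmetries. Both $p*|\Pi|([t,t+1),\cdot)$ and $|r^\varphi_t|/C_\varphi$ are at most $\varepsilon\langle t\rangle^{-2-\gamma}k_t$.

Let $\mu_0,\mu_1,\mu_2$ be the integrals of $1$, $s$ and $z_1^2/\sum_xx_1^2p(x)$ against $\Pi(ds,z)$ on $[0,T]$. All three are $O(\varepsilon)$. Put

$$\nu=\frac{a+\mu_0}{1+\mu_1},\qquad\varsigma=\frac{1+\mu_2}{1+\mu_1},\qquad G_t=e^{\nu t}P_{\varsigma t}.$$

Let $J_0=J_0(d)$ be a large constant, fixed in Section 7, and let

$$T_*=\inf\{t:|\log m_t|>J_0-1\}.$$

LEMMA 6.3. *If $T\le T_*$, then $|\nu|T\le J_0$ and $|\tau_t-p*G_t|\le C\varepsilon k_t$ for $t\le T$. Moreover*

$$\tau^\varphi=G*\tau_0^\varphi+G\star r^\varphi-H\star\tau^\varphi,\qquad\text{where }\ p*|H_t|\le C\varepsilon\langle t\rangle^{-1-\gamma}k_t.\tag{6.2}$$

PROOF. Work first with $t\le T\wedge(J_0/|\nu|)$. Put $H=\dot G-(p*G-G)-aG-\Pi\star G$. By the choice of $\nu$ and $\varsigma$,

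$$H=\mu_0G-\mu_1\dot G+\mu_2(p*G-G)-\Pi\star G.$$

Split $P$ as in Lemma 2.1. After smoothing by $p$, the part $P'$ contributes at most $C\varepsilon\langle t\rangle^{-2-\gamma}k_t$ to $|H_t|$.

For the smooth part, expand $G_{t-s}(y-z)$ to first order in $s$ and second order in $z$. By symmetry of $\Pi$, the Taylor polynomial cancels the first three terms of $H$, up to $C\varepsilon\langle t\rangle^{-3/2}k_t$. It remains to integrate the Taylor error against $|\Pi|$.

- Where $s+|z|^2\le t/2$, the error is at most $C((s+|z|^2)/\langle t\rangle)^{3/2}k_t(y)$.
- Elsewhere, bound the function and the polynomial separately. For $s\le t/4$ we then have $|z|^2\ge t/4$, and so $k_s(z)\le C(\langle s\rangle/\langle t\rangle)^2k_t(z)$.

Each region contributes at most $C\varepsilon\langle t\rangle^{-1-\gamma}k_t(y)$. This proves the bound on $H$.

Convolving (6.1) with $G$ gives (6.2). Since $\tau\le Ck$ by (I2), it follows that $|\tau_t-p*G_t|\le C\varepsilon k_t$. Hence $|m_t-e^{\nu t}|\le C\varepsilon$. If $|\nu|T>J_0$, the choice $t=J_0/|\nu|$ would contradict $T\le T_*$. □

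PROPOSITION 6.4. *For suitable $K$ and $K'$, $I(T)$ holds for every finite $T\le T_*$.*

PROOF. It suffices to prove $I(T)$ under the standing assumption, with $T\le T_*$.

*Step* 1: (I2). Choose $K$ so that $p*G_t\le\frac12Kk_t$; this choice depends only on $d$, $J_0$ and the constant in Lemma 4.2. A sparse pair has the profile $\omega$. By Lemmas 5.3(b) and 6.3, for such a pair

$$|\nabla_xF^y_t(A)-p*G_t(y-x)|\le C\varepsilon k_t(y-x),\tag{6.3}$$

and (I2) follows.

*Step* 2: (I1). Let $\lambda=\Lambda(A,x)$ and $\ell=\ell_t(A,x)$. For $t\le\lambda$ use Lemma 4.2. Otherwise run the coupling for time $\lambda$, and add the points of $D_\lambda$ one at a time. By (5.9),

$$\nabla_xF^y_t(A)\le E\sum_{z\in D_\lambda}\mathcal L(z)\,\ell_{t-\lambda}(\xi_\lambda,z)^{C\eta}\,k_{t-\lambda}(y-z),$$

where $\mathcal L(z)$ is computed from $\Lambda(\xi_\lambda,z)$. By Lemma 4.1, $\|\mathcal L(z)\|_q\le C_q\lambda\log^C(M\lambda)$ in the light cone. Also

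$$\|\ell_{t-\lambda}(\xi_\lambda,z)\|_q\le C_q\,\ell\,(M\lambda\langle z-x\rangle)^C.$$

To see this, use $F\le1$ for $u\le|z-x|$. For larger $u$, the ball defining $\bar F_u(\cdot,z)$ lies inside the one defining $\bar F_{u+\lambda}(\cdot,x)$. Then (5.1) and the definition of $\ell$ bound the mean of $F_u^{y'}(\xi_\lambda)$, and Lemma 5.1 with a union bound controls the fluctuations.

Since $\eta\to0$ as $M\to\infty$, Lemma 4.2 now gives $\nabla_xF^y_t(A)\le C\lambda^{C_0+2}M^{\kappa/2}\ell^\kappa k_t(y-x)$. This implies (I1).

*Step* 3: (I3). Let $1/a_*\le t\le T$ and $\Lambda(A,y)\le\log^2t$. Put

$$\theta=M^{-1/1000},\qquad s=\theta t,\qquad\bar\rho=K'/t,\qquad B=\xi^A_{t-s}.$$

Run the process for time $\sqrt t$, and then use $I(T')$. This gives $Ef^B\le(1+2\theta)\bar\rho$ on $B(y,(Mt)^3)$.

Let $B'$ be the set of $x\in B$ that lie in the light cone of $y$ and have $\zeta(x,t-s)=M$. For the other points $x$ of $B$ in the light cone, Lemma 5.2(a) and (5.2) give $\ell_s(B,x)\le\Xi$. So (I1) and Lemma 5.2(b,c) give

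$$F^y_t(A)\le EF^y_s(B')+M^{-1}\bar\rho.$$

For $x\in B'$ and $A'\subset B'\setminus\{x\}$, the pair $(A',x)$ has the profile $\rho_u=C/t+\omega_u$ on $[0,s]$. Thus $\Delta_s\le C\theta$, $\ \rho_0\le\theta$, and $\mathcal L$ is a power of $\log M$.

Let $\mathcal B=B(y,C_*\sqrt s)$. Choose $C_*$, independently of $K'$, so that

$$\sum_{x\notin\mathcal B}\tau_s(y-x)P(x\in B')\le\bar\rho/4.$$

Order $B'$, and let $A'$ be the set of predecessors of $x$. Let $j_x=|A'\cap\mathcal B|$ if $x\in\mathcal B$, and $j_x=0$ otherwise. We claim that

$$\nabla_xF^y_s(A')\le\tau_s(y-x)+\mathcal L\theta^2k_s(y-x)-c\,s\,k_s(0)^2j_x,\tag{6.4}$$

with $c$ independent of $K'$.

Apply (2.3) and (2.2). By (5.6) and Lemma 5.3(a), the term $2ef^\xi$ contributes at most $\mathcal L\Delta_s\rho_0k_s$. For $x\notin\mathcal B$, discard the term $-2bf^Af^D$. For $x\in\mathcal B$, keep it only at times $u\in[s/3,2s/3]$ and sites $z\in\mathcal B$. In that range, Lemmas 2.1 and 6.3 give $\tau_u(z-x)\ge ck_s(0)$. We also have the following bounds.

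- By Lemma 5.3(b) and monotonicity, $F^z_u(A')\ge cj_xk_s(0)$.
- By Lemma 5.3(c) and the remark after (5.6),
$$E[f^{A'_u}(z)f^{D_u}(z);\zeta(z,u)=M]\ge cj_xk_s(0)^2-\mathcal L\theta\rho_uk_s(0).$$
- On $\{\zeta(z,u)=M\}$, (6.3) gives $\nabla_zF^y_{s-u}(D_u)\ge ck_s(0)$.

Integrating over $u$ and summing over $z$ proves (6.4).

Let $Z=k_s(0)|B'\cap\mathcal B|$. Summing (6.4) and using Jensen's inequality gives

$$F^y_t(A)\le\sum_x\tau_s(y-x)P(x\in B')+\theta\bar\rho-cs(EZ)^2.$$

If $EZ\le\bar\rho/4K$, the sum is at most $\bar\rho/2$, and we are done. Otherwise, the sum is at most $m_s(1+2\theta)\bar\rho\le(1+3J_0\theta)\bar\rho$, while $cs(EZ)^2\ge cK'\theta\bar\rho/16K^2$. For $K'$ large enough, $F^y_t(A)\le\bar\rho$ in this case too. □

**7. Proofs of Theorem 1.1 and Propositions 3.1 and 3.2.** Let $\mathcal S^\pm$ be the set of $a\in[0,a_*]$ for which $T_*<\infty$ and $\log m_{T_*}=\pm(J_0-1)$. These sets are disjoint. By Lemma 6.3, $m_t=e^{\nu t}+O(\varepsilon)$ on $[0,T_*]$, so $m_t$ stays away from the opposite barrier. Since $m_t$ is jointly continuous in $(a,t)$, both sets are open in $[0,a_*]$.

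When $a=0$, $|\xi^0_t|$ is a supermartingale, so $0\notin\mathcal S^+$. When $a=a_*$, we have $\nu\ge a_*/2$ for every horizon, so $a_*\in\mathcal S^+$. Let $a_c$ be the largest point of $[0,a_*]\setminus\mathcal S^+$. It belongs to neither set. Hence $T_*=\infty$ at $a_c$, and all the estimates of Sections 5 and 6 hold there for all times. Put $\alpha_c=1-a_c$.

PROOF OF PROPOSITION 3.1. Since $|\nu|T\le J_0$ for all $T$, we may take $T=\infty$ and $\nu=0$ in (6.2). The Neumann series in $H$ converges in total variation. So $\tau^\varphi$ is the space–time convolution of $P_{\varsigma t}$ with a finite signed measure. Let $c_\varphi$ be the total mass of that measure, and put $\sigma^2=\varsigma\sum_xx_1^2p(x)$. In particular $m_t\to\vartheta:=c_{\varphi_0}=1+O(\varepsilon)$.

By the central limit theorem and Lemma 6.2, for each finite $D$ and fixed $j$,

$$\sup_x\big|\Phi_{Nt-j}(x+D)-c_\varphi h(D)S_t\phi(x/\sqrt N)\big|\to0.\tag{7.1}$$

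Here $h$ does not depend on $\varphi$ or $\phi$, and $h(\{0\})=1$. Since $\Lambda^*(D)\le C|D|$, Lemma 6.2 also gives $|\Phi_u(D)|\le C|D|^C$.

Define

$$J(A,x)=\Lambda(A,x)\vee\sup_u\bar F_u(A,x)/\omega_u.$$

By the coupling, $|\nabla_x\Phi_u(A)|\le C_\varphi\|\phi\|_\infty\sum_y\nabla_xF^y_u(A)$. So the first bound in the proposition follows from (I1).

Now use the profile (5.8), with $\ell$ replaced by $J$ and $\langle t\rangle^{-1}$ by $0$. Lemma 5.3(a) gives $\bar\Theta_s\le CJ^C\langle s\rangle^{-9/8}$. By (2.3) and (5.4)–(5.6),

$$|\nabla_x\Phi_{Nt}(A)-E\Phi_{Nt-j}(D_j)|\le C_\varphi\|\phi\|_\infty J^Cj^{-1/8}.$$

The set $D_j-x$ is dominated by a pure birth cluster, so (7.1) may be averaged over $D_j$, uniformly in $A$. The function $A-x\mapsto Eh(D_j-x)$ is continuous, by (2.1). It equals 1 at $\varnothing$, by the Markov property. Let $h_j$ be a local function within $1/j$ of it that ignores the spin at $0$. □

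PROOF OF PROPOSITION 3.2. By Lemma 4.1(d), $\Lambda(\xi_0^N,\cdot)\le\log M+C$. By (H), $k_u*1_{\xi^N_0}$ is at most $C(\langle u\rangle^{-d/2}+N^{-d/4})$ and at most $CN\langle u\rangle^{-d/2}$. So (5.1) gives

$$F^y_u(\xi^N_0)\le C\langle u\rangle^{\kappa-5/4}.$$

Hence $J\le C$ on subsets of $\xi^N_0$, and $\sup_sE|\xi^N_s|\le CN$ by (I1). By Lemma 5.2(a), $J(\xi^N_s,x)\le C\zeta(x,s)$. Summing Lemma 5.2(b,c) over $x$, and using (2.1), gives the moment bound.

By Proposition 3.1, $E|\xi^N_v|\sim\vartheta NX_0(1)$, uniformly for $v\in[Ns/2,Ns]$. By Lemma 5.2(b,c), sites with $\zeta(x,Ns)=M$ account for at least half of $E|\xi^N_{Ns}|$. For large $N$ such a site has the profile $2\omega$. Its flip rate is therefore at least $1/2$, and its gradient is at least $1/2$ by Lemma 5.3(b). This proves the last assertion. □

PROOF OF THEOREM 1.1. We have shown that $m_t\to\vartheta$ at $a_c$. By Fatou's lemma, $\liminf_t|\xi^0_t|<\infty$ a.s., so the process dies out. By comparison with attractive systems ([19], Theorem III.1.5), it remains only to prove survival for $a\in\mathcal S^+$.

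Let $T=T_*$ and $s=T/2$. Then $e^{\nu s}\ge e^{J_0/2-1}$, and $s\ge1/a_*$ because $\nu\le2a_*$. Put $y_i=iR\lfloor\sqrt s\rfloor e_1$. Let $\Psi_i(A)$ be the average of $F^y_s(A)$ over $y\in B(y_i,\sqrt s)$. Call $A$ a *seed at $i$* if

$$A\subset B(y_i,(Ms)^3),\qquad\Lambda(A,y_i)\le\log^2s,\qquad\Psi_i(A)\ge\omega_s.$$

We claim that for a seed at $i$,

$$E\Psi_{i\pm1}(\xi^A_s)\ge3\omega_s.\tag{7.2}$$

Put $n_0=\omega_s/k_s(0)$ and $\mathcal B_l=B(y_i,\sqrt s+ls^{1/4})$. Let

$$g_l=\max\{E|\xi_v^A\cap\mathcal B_l|:s-ls^{1/4}\le v\le s\}.$$

Then $g_1\ge cn_0$, and $g_l\le s^C$ for $l\le s^{1/4}$. So $g_{l+1}\le2g_l$ for some $1\le l\le C\log s$. Let $v$ attain $g_l$.

By Lemma 5.2(b,c), the expected number of $x\in\xi^A_v\cap\mathcal B_l$ with $\zeta(x,v)>M$ is at most $g_l/100$. By Lemma 5.1, $|\xi_v^A\cap\mathcal B_l|\ge g_l/2$ with probability at least $3/4$. So with probability at least $1/2$, the set $\xi^A_v\cap\mathcal B_l$ contains a set $A'$ of $\lceil cn_0\rceil$ points with $\zeta=M$.

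By (5.1), (5.2) and Lemma 5.2(a), these points have, within $A'$, the profile

$$\rho_u=\min\{C/s,\ (Ms)^{2\kappa}n_0k_u(0)\}+\omega_u.$$

Its integral is at most $M^{-c}$. Lemmas 2.1, 5.3(b) and 6.3 now give $F^y_{T-v}(A')\ge ce^{\nu s}\omega_s$ for $y\in B(y_{i\pm1},\sqrt s)$, where $c$ depends only on $d$. Choosing $J_0$ large proves (7.2).

The same lower bound applies to about $n_0$ points spread evenly over $B(0,\sqrt s)$, by Lemma 4.1(d) and (5.1). So a finite seed at $0$ exists. With positive probability $\xi^0_1$ contains it.

By (7.2), Lemmas 4.1 and 5.1, and (2.1), the process started from a seed at $i$ contains seeds at both $i\pm1$ at time $s$, outside an $s$-negligible event. This remains true if births outside $B(y_i,3(Ms)^3)$ are suppressed.

Now group $\lceil(Ms)^3\rceil$ consecutive steps, to the left and to the right, into one block. Since $M\le s^{200}$, the failure probability of a block tends to $0$ as $R\to\infty$. The range of dependence, measured in blocks, is bounded. The process therefore dominates a finitely dependent oriented percolation whose density is close to one, and such a percolation survives with positive probability ([14], Section 4). Hence $(\alpha_0,1-a)\in S$. □
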